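\documentclass{amsart}
\usepackage{amssymb}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{introA}{Theorem \ref{finitelength}}
\newtheorem*{introB}{Corollary \ref{binary}}
\newtheorem*{introC}{Theorem \ref{counter}}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{recollection}[theorem]{Recollection}
\newtheorem{observation}[theorem]{Observation}
\newtheorem{notation}[theorem]{Notation}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\FI}{\mathsf{FI}}
\newcommand{\Lc}{\mathcal{L}}
\newcommand{\Q}{\mathbb{Q}}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\rk}{rk}

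\title{Oligomorphic Calculus and the Finite Length Problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We carry the derivatives and Taylor coefficients of Arro's $\FI$-calculus over to smooth representations of oligomorphic groups. We use them to decide a question of Boja\'nczyk, Fijalkow, Klin, and Moerman: if $M$ is homogeneous in a finite relational language, must the permutation modules $k[M^n]$ have finite length? We show that they must, over every field, when the language is binary, and more generally when $M$ has finite rank. In these cases the simple modules are classified by their leading Taylor coefficients.

We then show that the general answer is no. We construct a structure $M$, homogeneous in a finite relational language, for which the top layer of a permutation module maps onto two copies of that same module. Over every field, $k[M^2]$ contains a densely ordered chain of submodules.
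\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

\subsection{Outline}

We set up a calculus for representations of oligomorphic groups, modeled on Arro's $\FI$-calculus \cite{Arro}, and apply it to the \emph{finite length problem}. Call a countable structure $M$ \emph{finitely homogeneous} if it is homogeneous in a finite relational language. The problem asks whether the $\Aut(M)$-module $k[M^n]$ then has finite length for every field $k$ and every $n$. It arose in the study of weighted register automata \cite{BFKM} and is restated as \cite[Question~1.2]{Evans}; the corresponding question about ascending chains goes back to \cite{CE}.

Finite length was first proved for a pure set \cite{ER,BFKM} and for $(\Q,<)$ \cite{BFKM}. The strongest earlier results are those of Yang, Boja\'nczyk, and Klin \cite{YBK}. Over every field, they treat free amalgamation classes in binary languages, with or without a generic order. In characteristic zero, they treat structures approximated by finite substructures with few orbits.

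The idea we take from \cite{Arro} is that a polynomial object is controlled, one layer at a time, by the group representations obtained by differentiating it along cubes and keeping only the germ at infinity. Smooth representations of the infinite symmetric group are such germs. For a general oligomorphic group $G$, the role of finite sets is played by a poset $\Lc$ of algebraically closed sets. We call $G$ \emph{distributive} if $\Lc$ is a distributive lattice with finite principal ideals.

In Section~\ref{secpoly} we define, for $G$ distributive and $A\in\Lc$, a derivative $\Delta^A$, and we prove that it is exact in every characteristic. In Section~\ref{seccoeff} we show that a polynomial module agrees, up to modules of lower degree, with the module induced from its leading Taylor coefficients. For the infinite symmetric group in characteristic zero this is part of the theory of Sam and Snowden \cite{SS}. We deduce the following, in which $G_A$ is the stabilizer of $A$.

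\begin{introA}
If $G$ is distributive, then every finitely generated smooth $G$-module over any field has finite length. The simple smooth modules correspond bijectively to conjugacy classes of pairs $(A,W)$, with $A\in\Lc$ and $W$ a finite-dimensional simple smooth $G_A$-module.
\end{introA}

The parameters are the analogs of those in Tsankov's classification of unitary representations \cite{Tsankov}.

In Section~\ref{sechomog} we turn to finitely homogeneous structures. We prove that those of finite rank have distributive automorphism groups (Theorem~\ref{distributive}). The closest earlier structure theorems assume that the theory is simple \cite{Koponen,BFM} or dependent \cite{OS}; we need neither assumption. Binary structures have finite rank by a lemma of Simon \cite{Simon}, so the binary case of the problem is solved without any condition on amalgamation:

\begin{introB}
Let $M$ be finitely homogeneous. If the language of $M$ is binary, or more generally if $M$ has finite rank, then $k[M^n]$ has finite length for every field $k$ and every $n$.
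\end{introB}

The proof works because passing to the layers of a module eventually lowers its degree. This suggests how to look for a counterexample: one should make a layer reproduce the module it came from. In $\FI$-calculus the top layer of the representable object of degree $2$ is the total fiber of a square \cite[\S3.2]{Arro}. For the leaves of a trivalent tree, the corresponding module maps onto the permutation module on the nodes of the tree. We assemble many such trees so that the nodes map back onto the pairs of leaves, while keeping the structure finitely homogeneous. This settles the general problem:

\begin{introC}
There is a finitely homogeneous structure $M$ such that, for every field $k$, the module $k[M^2]$ contains a chain of submodules of order type $\Q$. In particular, $k[M^2]$ is neither noetherian nor artinian.
\end{introC}

The proof, in Sections~\ref{secorchard} and~\ref{secloop}, can be read on its own. For consequences of such an example over a finite field, among them a negative answer to a question of Macpherson on closed normal subgroups, see \cite[Remarks~1.3]{Evans}.

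\subsection{Review of oligomorphic groups}

A structure is \emph{homogeneous} if every isomorphism between finitely generated substructures extends to an automorphism. A group $G$ of permutations of a countable set $M$ is \emph{oligomorphic} if it has finitely many orbits on each $M^n$. The automorphism group of a finitely homogeneous structure is an example.

A subgroup of $G$ is \emph{open} if it contains the stabilizer of a finite tuple from $M$. Open subgroups are again oligomorphic. A $G$-set or $G$-module is \emph{smooth} if all of its stabilizers are open. A smooth $G$-set is \emph{finitary} if it has finitely many orbits. Finitary sets are closed under finite products and remain finitary on restriction to an open subgroup. In particular, open normal subgroups have finite index.

By an \emph{element} we mean a member $a$ of any smooth $G$-set; these are the imaginaries of model theory. Finite tuples from $M$ are called \emph{real}. We write $G_a$ for the stabilizer of $a$ and $ab$ for the pair $(a,b)$. We write
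\[
    b\le a\quad\text{if the orbit } G_a\cdot b \text{ is finite.}
\]
This is a preorder in which $ab$ is the join of $a$ and $b$. We write $b<a$ if $b\le a$ and $a\not\le b$. Only finitely many conjugates of one element lie below another. Hence:
\begin{equation}\label{move}
    \text{if } b\not\le c \text{ and } d \text{ is any element, then } gb\not\le d \text{ for some } g\in G_c.
\end{equation}

Let $\Lc$ be the poset associated to this preorder. If $A$ is the class of $a$, then $G_a\subseteq G_A$, and $ga\le a$ for all $g\in G_A$. So $A$ is itself an element, equivalent to $a$, and we identify the two when only the preorder matters.

We will once use Neumann's lemma: if every point of a finite set $E$ has infinite orbit under a group $H$, then $hE\cap E=\emptyset$ for some $h\in H$. For this and for Fra\"iss\'e's theorem, see \cite{Hodges}.

\subsection{Notation}

Fix a field $k$. All modules are smooth and $k$-linear, and $\Ext$ is taken in the Grothendieck category of smooth modules. We write $k[X]$ for the permutation module on $X$ and $[m]$ for $\{1,\ldots,m\}$.

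In Sections~\ref{secpoly} and~\ref{seccoeff}, $G$ is distributive. Let $\Omega$ be the set of join-irreducible members of $\Lc$, the least member excluded. If $p\in\Omega$ and $p\le ab$, then $p\le a$ or $p\le b$. By Birkhoff's theorem, $\Lc$ is the lattice of finite downward closed subsets of $\Omega$. We write $|A|$ for the cardinality of $A\in\Lc$ viewed in this way.

The \emph{support} of a vector $v$ is its class
\[
    \supp v=\{p\in\Omega: G_v\cdot p\text{ is finite}\}.
\]
We have $\supp(v+w)\subseteq\supp v\cup\supp w$, and module maps do not enlarge supports.

\section{Polynomial modules}\label{secpoly}

\subsection{Derivatives}

\begin{definition}
For a module $V$ and $A\in\Lc$, let $\partial_AV$ be the span of the vectors whose support does not contain $A$. The \emph{derivative} of $V$ at $A$ is the $G_A$-module
\[
    \Delta^AV=V/\partial_AV.
\]
We call $V$ \emph{$n$-polynomial} if $\Delta^AV=0$ whenever $|A|>n$.
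\end{definition}

\begin{remark}
The space $\Delta^AV$ is the total cokernel of the cube that assigns to $S\subseteq A$ the subspace $\{v:\supp v\cap A\subseteq S\}$. It is the counterpart of the total cofiber $\Delta^n$ of \cite[\S3.3]{Arro}, evaluated at infinity.
\end{remark}

\begin{observation}\label{fgpoly}
Since $\Delta^\emptyset V=V$, only the zero module is $(-1)$-polynomial. If $V$ is generated by $v_1,\ldots,v_m$, then $\Delta^AV=0$ unless a conjugate of $A$ is contained in some $\supp v_j$. So $V$ is $n$-polynomial for some $n$, and $\Delta^AV\neq0$ for only finitely many orbits of $A$.
\end{observation}

The alternating sums in the next lemma generalize the ``cogs'' of \cite{BFKM,YBK}.

\begin{lemma}\label{cube}
Let $A\in\Lc$ and let $v_1,\ldots,v_m$ be vectors in a module. There is an operator
\[
    \delta=(1-g_e)\cdots(1-g_1),\qquad g_i\in G,\quad e\le|A|,
\]
such that for each $j$:
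\begin{enumerate}
\item $\delta v_j-v_j$ is a signed sum of conjugates of $v_j$ whose supports do not contain $A$;
\item if $A\not\subseteq\supp v_j$, then $\delta v_j=0$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $p_1,\ldots,p_e$ be the maximal members of $A$. For $S\subseteq[e]$, write $g_S$ for the product of the $g_i$ with $i\in S$, in decreasing order. Suppose that $g_1,\ldots,g_{i-1}$ have been chosen, and put
\[
    X_i=\{g_Sv_j: S\subseteq[i-1],\ j\in[m]\}.
\]
Let $c$ be the tuple consisting of the $p_l$ with $l\ne i$ and of the members of $X_i$ whose support omits $p_i$. Since $p_i$ lies below no entry of $c$, we have $p_i\not\le c$. By \eqref{move}, we can choose $g_i\in G_c$ such that $g_i^{-1}p_i$ lies in the support of no member of $X_i$.

If $i=\max S$, then $p_i\notin\supp g_Sv_j$. This proves (1). For (2), choose $i$ with $p_i\notin\supp v_j$. For $S\subseteq[i-1]$, the product $g_S$ fixes $p_i$. So $\supp g_Sv_j$ omits $p_i$, and $g_i$ fixes $g_Sv_j$. Hence $(1-g_i)\cdots(1-g_1)v_j=0$.
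\end{proof}

\begin{proposition}\label{exact}
The functor $\Delta^A$ is exact. In particular, $n$-polynomial modules are closed under subquotients and extensions.
\end{proposition}
\begin{proof}
It suffices to show that $\partial_A$ is exact. Let $U\subseteq V$ be a submodule.

Suppose that $u\in U$ is a sum of vectors $v_j\in V$ whose supports do not contain $A$. Apply Lemma~\ref{cube} to $u$ and the $v_j$. Then $\delta u=0$, so $u=u-\delta u\in\partial_AU$. Thus $U\cap\partial_AV=\partial_AU$.

Now let $\bar v\in V/U$ have support omitting some $p\in A$, and let $v$ be a lift. By \eqref{move}, there is $g\in G_{\bar v}$ with $g^{-1}p\notin\supp v$. Then $gv$ is a lift of $\bar v$ lying in $\partial_AV$. Thus $\partial_AV\to\partial_A(V/U)$ is onto.
\end{proof}

\subsection{Small modules}

To induct on degree, we will need to know that certain kernels are finitely generated.

\begin{definition}
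A module $V$ is \emph{small} if $\Ext^i(V,-)$ preserves filtered colimits for every $i\ge0$.
\end{definition}

\begin{lemma}\label{small}
Small modules have the following properties.
\begin{enumerate}
\item If two terms of a short exact sequence are small, so is the third.
\item If $V$ is finitely generated and $V/U$ is small, then $U$ is finitely generated.
\item If $H\subseteq G$ is open and $W$ is a finite-dimensional $H$-module, then $kG\otimes_{kH}W$ is small.
\end{enumerate}
\end{lemma}
\begin{proof}
Part (1) follows from the five lemma.

For (2), write $V/U$ as the filtered colimit of the $V/U'$ with $U'\subseteq U$ finitely generated. The identity of $V/U$ lifts to some $V/U'$. Then $U/U'$ is a direct summand of $V/U'$, so it is finitely generated.

For (3), restriction to $H$ and $W^*\otimes-$ are exact, preserve colimits, and have exact left adjoints. Therefore
\[
    \Ext_G^i(kG\otimes_{kH}W,V)\cong\Ext_H^i(k,W^*\otimes V).
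\]
It remains to show that $k$ is small for any oligomorphic group. We use the standard argument for coherent topoi \cite[Expos\'e~VI]{SGA}.

For $X$ finitary, the functor $J\mapsto J(X)=\Hom(k[X],J)$ preserves filtered colimits. A surjection $Y\to X$ of finitary sets gives an exact complex
\[
    \cdots\to k[Y\times_XY]\to k[Y]\to k[X]\to0.
\]
Call $J$ \emph{flasque} if $\Hom(-,J)$ keeps all such complexes exact. Injective modules are flasque, and so are filtered colimits of flasque modules.

Let $0\to J\to J'\to J''\to0$ be exact, with $J$ flasque and $J'$ injective. A member of $J''(X)$ lifts to some $s\in J'(Y)$ for a suitable surjection $Y\to X$. The coboundary of $s$ is a cocycle in $J(Y\times_XY)$. After correction by a member of $J(Y)$, the lift $s$ therefore descends to $J'(X)$. So $J'(X)\to J''(X)$ is onto for every finitary $X$. It follows that $\Ext^1(k,J)=0$ and that $J''$ is flasque. By dimension shifting, $\Ext^i(k,J)=0$ for all $i>0$.

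Finally, take functorial injective resolutions of the terms of a filtered diagram. Their colimit is a flasque resolution of the colimit, so it computes $\Ext^*(k,-)$. Hence $k$ is small.
\end{proof}

\section{Taylor coefficients}\label{seccoeff}

\subsection{Cohomogeneous modules}

\begin{definition}
For $A\in\Lc$ and $W$ a finite-dimensional $G_A$-module, put
\[
    I(A,W)=kG\otimes_{kG_A}W=\bigoplus_{g\in G/G_A}gW.
\]
Following \cite[\S3.1]{Arro}, we call a finite direct sum of such modules with $|A|=n$ \emph{$n$-cohomogeneous}. If $V$ is $n$-polynomial, we call the modules $\Delta^AV$ with $|A|=n$ its \emph{$n$th Taylor coefficients}.
\end{definition}

\begin{observation}\label{induced}
The group $G_A$ acts on $W$ through a finite quotient, so each nonzero vector of $gW$ has support $gA$. Moreover, the stabilizer of any vector permutes its finitely many nonzero components. So a vector with a nonzero component in $W$ has support containing $A$.

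It follows that $I(A,W)$ is $|A|$-polynomial and that projection to $W$ identifies $\Delta^AI(A,W)$ with $W$. If $|B|=|A|$ and $B$ is not conjugate to $A$, then $\Delta^BI(A,W)=0$.
\end{observation}

The next proposition is our version of the classification of homogeneous $\FI$-objects in \cite[\S3.1]{Arro}.

\begin{proposition}\label{unit}
Let $V$ be finitely generated and $n$-polynomial. The projections define a map
\[
    \eta:V\to\bigoplus_{|A|=n}\Delta^AV.
\]
Its target is $n$-cohomogeneous, and its kernel and cokernel are $(n-1)$-polynomial.
\end{proposition}
\begin{proof}
A vector $v$ maps to zero in $\Delta^AV$ unless $A\subseteq\supp v$. So $\eta$ is a well-defined map of $G$-modules.

Let $|A|=n$ and $\xi\in\Delta^AV$, viewed as a vector of the target. We claim that $\supp\xi\subseteq A$. If not, let $q$ be minimal in $\supp\xi\setminus A$. Then $B=A\cup\{q\}$ is downward closed, and $\Delta^BV=0$. So $V$ is the sum of $\partial_AV$ and the subspace of vectors whose support omits $q$. Hence $\xi$ is the class of a vector $v$ with $q\notin\supp v$. But $G_v\cap G_A$ fixes $\xi$, so $\supp\xi\subseteq\supp v\cup A$. This is a contradiction.

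Thus $G_A$ has finite orbits on $\Delta^AV$. The space $V$ is spanned by finitely many $G$-orbits, hence by finitely many $G_A$-orbits. So $\Delta^AV$ is finite-dimensional, and the target of $\eta$ is $n$-cohomogeneous by Observation~\ref{fgpoly}. By Observation~\ref{induced}, $\Delta^B\eta$ is an isomorphism whenever $|B|\ge n$. Proposition~\ref{exact} finishes the proof.
\end{proof}

\begin{proposition}\label{socle}
If $W$ is simple, then $I(A,W)$ has a least nonzero submodule $L(A,W)$. The quotient $I(A,W)/L(A,W)$ is $(|A|-1)$-polynomial.
\end{proposition}
\begin{proof}
A nonzero submodule $U$ contains a vector with a nonzero component in $W$. Since $W$ is simple, $U$ projects onto $W$; that is, $\Delta^AU=W$. By exactness, $\Delta^A(U\cap U')=W$ for any two nonzero submodules $U$ and $U'$. So finite intersections of nonzero submodules are nonzero.

Fix $0\ne w\in W$. A nonzero submodule $U$ contains a vector $w+\sum_j v_j$, with the $v_j$ in the other summands $gW$. Apply Lemma~\ref{cube} to $w$ and the $v_j$. We find that $U$ contains $\delta w$, which is nonzero because its component in $W$ is $w$.

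The vector $\delta w$ is a signed sum of at most $2^{|A|}$ conjugates of $w$, and such sums form finitely many $G$-orbits. So there is a finite list of nonzero submodules such that every nonzero submodule contains one of them. Their intersection is $L(A,W)$. The last assertion follows from $\Delta^AL(A,W)=W$ and Observation~\ref{induced}.
\end{proof}

\subsection{Finite length from coefficients}

\begin{theorem}\label{finitelength}
If $G$ is distributive, then every finitely generated smooth $G$-module over any field has finite length. The simple smooth modules correspond bijectively to conjugacy classes of pairs $(A,W)$, with $A\in\Lc$ and $W$ a finite-dimensional simple smooth $G_A$-module.
\end{theorem}
\begin{proof}
We show by induction on $n$ that every finitely generated $n$-polynomial module is small and of finite length. The case $n=-1$ is trivial.

Let $|A|=n$. For $W$ simple, $I(A,W)$ has finite length by Proposition~\ref{socle} and the inductive hypothesis. Since $I(A,-)$ is exact, every $n$-cohomogeneous module has finite length. It is also small, by Lemma~\ref{small}(3).

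Now let $V$ be finitely generated and $n$-polynomial, and let $\eta$ be as in Proposition~\ref{unit}. The cokernel of $\eta$ is finitely generated and $(n-1)$-polynomial, hence small. So the image of $\eta$ is small and of finite length. By Lemma~\ref{small}(2), the kernel of $\eta$ is finitely generated. It is $(n-1)$-polynomial, so it is small and of finite length as well. Therefore so is $V$.

Let $V$ be simple, and let $n$ be least such that $V$ is $n$-polynomial. Then $\eta\ne0$, so $V$ embeds in an $n$-cohomogeneous module. Filtering the coefficients, we see that $V$ embeds in some $I(A,W)$ with $W$ simple, whence $V\cong L(A,W)$. The $n$th Taylor coefficients of $L(A,W)$ recover $(A,W)$ up to conjugacy.
\end{proof}

\section{Finitely homogeneous structures}\label{sechomog}

\subsection{A rank}

In this subsection and the next, $M$ is finitely homogeneous and $G=\Aut(M)$. The rank below is the thorn-rank used in \cite{Simon,OS}. Its basic properties are known, but we include the short proofs.

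\begin{definition}
A \emph{ladder} of length $n$ for $a$ over $c$ is a chain of elements
\[
    c\le b_1<b_1'\le b_2<b_2'\le\cdots\le b_n<b_n'
\]
with $b_i'\le b_ia$ for each $i$. The pairs $(b_i,b_i')$ are its \emph{rungs}. We let $\rk(a/c)$ be the supremum of the lengths of such ladders, and we write $\rk(a)$ when $c$ is the empty tuple. We say that $M$ has \emph{finite rank} if $\rk(a)<\infty$ for every element $a$.
\end{definition}

Rank increases with $a$, decreases with $c$, and vanishes exactly when $a\le c$.

\begin{lemma}\label{rank}
Let $a,b,c,d$ be elements.
\begin{enumerate}
\item Given a ladder $(b_i,b_i')$ for $a$ over $c$, there is $d'\in G_c\cdot d$ such that $(b_id',b_i'd')$ is a ladder for $a$ over $cd'$.
\item We have $\rk(ab/c)=\rk(a/bc)+\rk(b/c)$.
\end{enumerate}
\end{lemma}
\begin{proof}
For (1), we may move $a$ and the ladder instead of $d$. For $i=1,\ldots,n$ in turn, use \eqref{move} to arrange $b_i'\not\le b_id$, by an automorphism fixing $c$, $b_i$, and the earlier rungs.

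For (2), take a ladder $(e_i,e_i')$ for $ab$ over $c$. The rungs with $e_i'\le e_ib$ form a ladder for $b$ over $c$. For the remaining rungs, the pairs $(e_ib,e_i'b)$ form a ladder for $a$ over $bc$. This gives one inequality.

Conversely, take a ladder for $b$ over $c$, with last term $d$, and a ladder for $a$ over $bc$. By (1), we can conjugate the first by $G_{bc}$ so that the second remains a ladder after $d$ is joined to its terms. Their concatenation is a ladder for $ab$ over $c$.
\end{proof}

\begin{lemma}[{\cite[Lemma~7.1]{Simon}}]\label{binaryrank}
If the language of $M$ is binary, then $M$ has finite rank.
\end{lemma}
\begin{proof}
Every element lies below a real tuple, so it suffices to bound $\rk(a)$ for $a$ real. For real $d$, let $P(d)$ be the finite set of $G$-orbits of pairs $(a,ga)$ with $g\in G_d$. We show by induction that $\rk(a/d)\ge n$ implies $|P(d)|>n$. This is clear for $n=0$.

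Take a ladder of length $n+1$ for $a$ over $d$, and put $e=b_1'$. By Lemma~\ref{rank}(1), applied over $db_1$, there is a real $d_1$ extending $d$ such that
\[
    G_{d_1}\subseteq G_{b_1},\qquad e\not\le d_1,\qquad e\le d_1a,\qquad \rk(a/d_1e)\ge n.
\]
By the same lemma, there is a real $d_2$ extending $d_1$ with $G_{d_2}\subseteq G_e$ and $\rk(a/d_2)\ge n$.

Let $E$ be the finite set of $G_{d_1}$-conjugates of $e$ below $d_1a$. By Neumann's lemma, $E\cap gE=\emptyset$ for some $g\in G_{d_1}$. Suppose that $(a,ga)$ were conjugate to $(a,ha)$ with $h\in G_{d_2}$. As the language is binary, $(d_1,a,ga)$ would be conjugate to $(d_1,a,ha)$. Then $E\cap hE$ would be empty, although it contains $e$. So $P(d_2)\subsetneq P(d)$, which completes the induction.
\end{proof}

\subsection{A lattice}

Throughout this subsection, $M$ has finite rank and its relations have arity at most $r$, where $r\ge2$.

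\begin{notation}
Put $\iota(a;b\mid c)=\rk(a/c)-\rk(a/bc)\ge0$. By Lemma~\ref{rank}(2), this is symmetric in $a$ and $b$ and satisfies the chain rule
\[
    \iota(a;bb'\mid c)=\iota(a;b\mid c)+\iota(a;b'\mid bc).
\]
We write $a\perp_cb$ if $\iota(a;b\mid c)=0$. In that case, every element below both $ac$ and $bc$ lies below $c$. By Lemma~\ref{rank}(1), any $b$ has a $G_c$-conjugate $b'$ with $a\perp_cb'$.

A finite family is \emph{independent} over $c$ if its rank over $c$ is the sum of the ranks of its members over $c$. We will use the \emph{exchange property}: if $\rk(u/c)\le1$, $x\le cu$, and $x\not\le c$, then $u\le cx$.
\end{notation}

\begin{observation}\label{firstrung}
Let $a\not\le c$, and let $(c',e)$ be the first rung of a longest ladder for $a$ over $c$. Then
\[
    c\le c'<e\le c'a,\qquad a\perp_cc',\qquad \rk(e/c')=1,\qquad \iota(a;e\mid c)=1.
\]
Given any $d$, we may conjugate $(c',e)$ by $G_{ac}$ so that also $ad\perp_cc'$.
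\end{observation}

\begin{recollection}\label{ramsey}
We use two results from \cite{GRS}.

The product Ramsey theorem has the following consequence. Fix $N$, $m$, and a number of colors, and color the $r$-tuples of points of $[m']^N$. If $m'$ is large, there is a product of $N$ sets of size $m$ on which the color of $(\eta^1,\ldots,\eta^r)$ depends only on the $N$ order types of the tuples $(\eta^1_l,\ldots,\eta^r_l)$. Order types here record equalities as well as inequalities.

The Hales--Jewett theorem says that, for a fixed number of colors and $N$ large, every coloring of $[r]^N$ has a monochromatic line. A line is given by a nonempty $Z\subseteq[N]$ and letters $w_l\in[r]$ for $l\notin Z$. It consists of the $r$ words that have these letters outside $Z$ and are constant on $Z$.
\end{recollection}

The next lemma is the only place in this subsection where bounded arity is used. It is in the spirit of Macpherson's Ramsey-theoretic proof that finitely homogeneous structures interpret no infinite group \cite{Mac}.

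\begin{lemma}\label{circuits}
For each element $x$ there is an $N$ with the following property. If $u_1,\ldots,u_N$ have rank $1$ over $c$ and are independent over $c$, and if $x\le cu_1\cdots u_N$, then some $u_l$ can be omitted from this inequality.
\end{lemma}
\begin{proof}
Choose a real $\tilde x$ with $G_{\tilde x}\subseteq G_x$. Let $\kappa$ be the number of orbits on $(G\cdot\tilde x)^r$, and let $O$ be the set of order types of $r$-tuples of integers. Choose $N\ge2$ so that the Hales--Jewett theorem applies to colorings of $[r]^N$ with $\kappa^{|O|^r}$ colors. Suppose that $c,u_1,\ldots,u_N$ is a counterexample, and let $m$ be large.

\emph{An array.} For $l=1,\ldots,N$ in turn, replace $u_l$ by many elements $u_{l,1},u_{l,2},\ldots$, each conjugate to $u_l$ under the stabilizer of $c$ and of the other members of the current family. By \eqref{move}, we can keep the whole family independent over $c$. For each multi-index $\eta$ there is then $g_\eta\in G_c$ sending every $u_l$ to $u_{l,\eta_l}$. Put $x_\eta=g_\eta x$ and $\tilde x_\eta=g_\eta\tilde x$.

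The element $x_\eta$ lies below $cu_{1,\eta_1}\cdots u_{N,\eta_N}$. By exchange, $u_{l,\eta_l}$ lies below the join of $c$, $x_\eta$, and the $u_{l',\eta_{l'}}$ with $l'\ne l$. Independence therefore gives, for each $l$:
\begin{equation}\label{needed}
    x_\eta\text{ is not below the join of $c$ and all the $u_{l',i}$ other than } u_{l,\eta_l}.
\end{equation}
By Recollection~\ref{ramsey}, we may assume that $\eta$ ranges over $[m^r]^N$ and that the orbit of $(\tilde x_{\eta^1},\ldots,\tilde x_{\eta^r})$ is a function $\chi(o_1,\ldots,o_N)$ of the coordinatewise order types.

Color a word $w\in[r]^N$ by the function
\[
    O^r\ni(o(1),\ldots,o(r))\longmapsto\chi\bigl(o(w_1),\ldots,o(w_N)\bigr).
\]
Take a monochromatic line, given by $Z$ and $(w_l)_{l\notin Z}$.

\emph{Two conjugate families.} Let $P=[m]^r$, and let $\phi_0:P\to[m^r]$ give the position in lexicographic order. For $j\in[r]$, let $\phi_j:P\to[m^{r-1}]$ delete the $j$th coordinate and then give the lexicographic position. For $0\le j\le r$ and $p\in P$, define a multi-index $\eta(j,p)$ by
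\[
    \eta(j,p)_l=\begin{cases}\phi_j(p)&l\in Z,\\ \phi_{w_l}(p)&l\notin Z.\end{cases}
\]

Let $p_1,\ldots,p_r\in P$. At most $r-1$ coordinates occur as the first place where two of these points differ, since after sorting it suffices to compare consecutive points. Let $j$ be a coordinate that does not occur. Then $\phi_0$ and $\phi_j$ give $(p_1,\ldots,p_r)$ the same order type. So $(\tilde x_{\eta(0,p_i)})_i$ is conjugate to $(\tilde x_{\eta(j,p_i)})_i$. Because the line is monochromatic, the latter is conjugate to $(\tilde x_{\eta(1,p_i)})_i$.

The relations of $M$ have arity at most $r$. By homogeneity, the entire families $(\tilde x_{\eta(0,p)})_{p\in P}$ and $(\tilde x_{\eta(1,p)})_{p\in P}$ are therefore conjugate. Hence so are $(x_{\eta(0,p)})_{p\in P}$ and $(x_{\eta(1,p)})_{p\in P}$.

\emph{Their ranks.} Apply \eqref{needed} with some $l\in Z$. Since $\phi_0$ is injective, no member of $(x_{\eta(0,p)})_p$ lies below the join of the others. So this family has rank at least $m^r$. The family $(x_{\eta(1,p)})_p$ lies below the join of $c$ and the $u_{l,i}$ with $i\le m^{r-1}$. So it has rank at most $\rk(c)+Nm^{r-1}$. For $m$ large this is a contradiction.
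\end{proof}

The reduction to rank $1$ in the next proof is modeled on the study of trivial stable theories in \cite{Goode}.

\begin{proposition}\label{free}
If $a\perp_cb$, then $a\perp_{cd}b$ for every $d$.
\end{proposition}
\begin{proof}
Take a counterexample minimizing $\rk(a/c)+\rk(b/c)+\rk(d/c)$. All three ranks are positive.

Suppose that one of the three elements, call it $v$, has rank at least $2$ over $c$. Apply Observation~\ref{firstrung} to $v$, with $abd\perp_cc'$. Replacing $c$ by $c'$ does not change the rank of any join of $a$, $b$, and $d$. So we may assume that there is $e$ with $c<e<cv$.

If $v=d$, minimality gives first $a\perp_eb$ and then $a\perp_{ed}b$. As $ed$ is equivalent to $cd$, this is a contradiction. If $v=a$, the chain rule gives $e\perp_cb$ and $a\perp_eb$. Minimality then gives $e\perp_{cd}b$ and $a\perp_{ed}b$, and hence $a\perp_{cd}b$, again a contradiction. The case $v=b$ is symmetric.

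So $a$, $b$, and $d$ have rank $1$ over $c$. Since $a\perp_cb$ and $a\not\perp_{cd}b$, they form a \emph{triangle}: they are pairwise independent over $c$, and each lies below the join of $c$ and the other two.

We now contradict Lemma~\ref{circuits} for $x=a$. For every $N\ge2$ we construct $u_1,\ldots,u_N$, independent over $c$ and each $G_c$-conjugate to a vertex of the triangle, such that $a\le cu_1\cdots u_N$ and no $u_l$ can be omitted. For $N=2$, take $b$ and $d$.

Given $u_1,\ldots,u_N$, use \eqref{move} to choose a $G_c$-conjugate $\{u_N,y,z\}$ of the triangle with $y\not\le cu_1\cdots u_N$. The family $u_1,\ldots,u_{N-1},y,z$ has the same join with $c$ as $u_1,\ldots,u_N,y$. So it is independent over $c$, and $a$ lies below this join.

If some $u_l$ with $l<N$ could be omitted, exchange would put $u_l$ below the join of $c$ and the other members. If one of $y,z$ could be omitted, exchange would put $u_N$, and hence the omitted element, below the join of $c$ and the other members. Both contradict independence, so the construction continues.
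\end{proof}

By Proposition~\ref{free} and the chain rule, $a\perp_cb$ and $a\perp_cb'$ together imply $a\perp_cbb'$. In particular, pairwise independent families are independent.

\begin{lemma}\label{common}
If $\iota(a;b\mid c)=1$, then some element $e\not\le c$ lies below both $ac$ and $bc$.
\end{lemma}
\begin{proof}
Consider the set
\[
    e(a,b)=\{Y\in\Lc: c\le Y\text{ and }a\perp_Yb\}.
\]
It is fixed by $G_{abc}$, so it is an element below $abc$. We show that $e=e(a,b)$ works.

Let $n=\rk(a/c)$, and choose $G_{ac}$-conjugates $b_0,\ldots,b_n$ of $b$ that are independent over $ac$. If they were also independent over $c$, we would have $\iota(a;b_0\cdots b_n\mid c)=n+1$, which is impossible. So two of them, say $b'$ and $b''$, satisfy $\iota(b';b''\mid c)\ge1$. The chain rule gives
\[
    \iota(b';b''\mid c)+\iota(b';a\mid b''c)=\iota(b';a\mid c)+\iota(b';b''\mid ac)=1.
\]
Hence $a\perp_{b''c}b'$.

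If $Y\in e(a,b'')$, then $a\perp_Yb''$, and $a\perp_{Yb''}b'$ by Proposition~\ref{free}. So $Y\in e(a,b')$. By symmetry, $e(a,b')=e(a,b'')$. This element lies below both $ab'c$ and $ab''c$, hence below $ac$. Conjugating by $G_{ac}$ gives $e\le ac$. Interchanging $a$ and $b$ gives $e\le bc$.

Suppose that $e\le c$. Then there is a $G_{ce}$-conjugate $a'$ of $a$ with $ab\perp_ca'$. The class of $ac$ belongs to $e$, so the class of $a'c$ does too. But $\iota(a;b\mid a'c)=\iota(a;b\mid c)=1$, a contradiction.
\end{proof}

\begin{theorem}\label{distributive}
If $M$ is finitely homogeneous and has finite rank, then $\Aut(M)$ is distributive.
\end{theorem}
\begin{proof}
Rank is strictly increasing on $\Lc$, so principal ideals have finite height. Any two elements have a meet, namely a common lower bound of greatest rank.

We first show that if $c<b$, then there is $e$ with $c<e\le b$ and $\rk(e/c)=1$. Observation~\ref{firstrung} provides $e'$ with $\iota(b;e'\mid c)=1$. Lemma~\ref{common} then provides $e>c$ below both $b$ and $e'c$. Its rank is $\rk(e/c)=\iota(e;e\mid c)\le\iota(b;e'\mid c)=1$.

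Now let $c=a\wedge b$. We claim that $a\perp_cb$. By the preceding paragraph, there is a chain $c=b_0<\cdots<b_n=b$ with $\rk(b_i/b_{i-1})=1$. If the claim fails, then the first $b_i$ with $a\not\perp_cb_i$ has $\iota(a;b_i\mid c)=1$. Lemma~\ref{common} then gives a common lower bound of $a$ and $b$ that is not below $c$, which is absurd.

By Proposition~\ref{free}, we have $a\perp_{cd}b$ for every $d$. Therefore
\[
    (a\vee d)\wedge(b\vee d)=(a\wedge b)\vee d,
\]
so $\Lc$ is distributive. Its principal ideals are distributive lattices of finite height, hence finite.
\end{proof}

\begin{corollary}\label{binary}
Let $M$ be finitely homogeneous. If the language of $M$ is binary, or more generally if $M$ has finite rank, then $k[M^n]$ has finite length for every field $k$ and every $n$.
\end{corollary}
\begin{proof}
The module $k[M^n]$ is finitely generated. Apply Lemma~\ref{binaryrank}, Theorem~\ref{distributive}, and Theorem~\ref{finitelength}.
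\end{proof}

\begin{example}
Corollary~\ref{binary} covers the generic partial order, all homogeneous directed graphs, and all homogeneous metric spaces with finitely many distances. It also covers every finitely homogeneous structure with a simple theory, in any arity. Indeed, such a structure has finite SU-rank \cite{BFM}, and each rung of a ladder is a forking extension.
\end{example}

\subsection{An orchard}\label{secorchard}

We now build the counterexample. Its building blocks are the trivalent trees of \cite{Cameron}. Trees whose vertices carry further trees also appear, with different gluing data, in \cite{AM}.

\begin{recollection}
A \emph{trivalent tree} is a finite, possibly empty, tree in which every vertex is a \emph{node}, of degree $3$, or a \emph{leaf}, of degree at most $1$. A node divides the leaves into three \emph{branches}. Three distinct leaves lie in three different branches of exactly one node, their \emph{median}.

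The tree is determined by the relation on quadruples of distinct leaves which says that the path from $a$ to $a'$ misses the path from $b$ to $b'$. Restricting this relation to a set of leaves corresponds to taking the subtree they span and suppressing its vertices of degree $2$.
\end{recollection}

\begin{definition}
An \emph{orchard} consists of the following data.
\begin{enumerate}
\item A finite, possibly empty, rooted tree $T$. We call its vertices \emph{sites}, and we order them so that the root is least.
\item For each site $t$, a trivalent tree $D_t$ with leaf set $\Lambda_t$. Each node of $D_t$ carries a sign, $+$ or $-$, and a numbering of its branches by $0,1,2$.
\item For each edge of $T$ from a site $t$ to a child of $t$, a \emph{label} in $\Lambda_t\times\Lambda_t$.
\item For each node $u$ of $D_t$, a site $\pi(u)<t$, called its \emph{pointer}.
\end{enumerate}
For $t<s$, let $(\lambda_1(t,s),\lambda_2(t,s))$ be the label of the first edge on the path from $t$ to $s$.

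We regard an orchard as a structure on the set of its sites and leaves. Its functions are:
\begin{itemize}
\item the meet $\wedge$ of two sites;
\item the map $\sigma$ sending a leaf to its site;
\item the maps $\lambda_1$ and $\lambda_2$;
\item the map sending three distinct leaves at one site to the pointer of their median.
\end{itemize}
Outside these domains, a function returns its first argument. The relations are a predicate for the sites, the quaternary relation describing the trees $D_t$, and one ternary relation for each sign. The latter holds of $(a_0,a_1,a_2)$ if these leaves have a median of that sign with $a_i$ in branch $i$.
\end{definition}

Substructures of orchards are orchards. The next lemma is the reason for placing the labels on the edges of a tree.

\begin{lemma}\label{closure}
There is a finite list of terms with the following property. In any orchard, the substructure generated by a set $X$ consists of the values of these terms on tuples from $X$.
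\end{lemma}
\begin{proof}
Note that $\sigma$ fixes sites. Define
\begin{align*}
    T_1&=\{\sigma(x)\wedge\sigma(y):x,y\in X\},\\
    L_1&=\{\text{leaves in }X\}\cup\{\lambda_i(t,s):t,s\in T_1,\ t<s\},\\
    T_2&=T_1\cup\{\pi(u):u\text{ is the median of three leaves in }L_1\},\\
    L_2&=L_1\cup\{\lambda_i(t,s):t\in T_2,\ s\in T_1,\ t<s\}.
\end{align*}
It suffices to show that $T_2\cup L_2$ is closed under the functions. Closure under $\sigma$ is clear.

The set $T_1$ is closed under meets, and each member of $T_2$ lies below a member of $T_1$. If $t\le s$ and $t'\le s'$ in a rooted tree, then $t\wedge t'$ is one of $t$, $t'$, and $s\wedge s'$. So $T_2$ is closed under meets. Also $\lambda_i(t,s)=\lambda_i(t,s')$ whenever $t<s\le s'$, which gives closure under $\lambda_1$ and $\lambda_2$.

It remains to see that $L_2$ has no new medians. At a site of $T_1$, the sets $L_1$ and $L_2$ have the same leaves. Let $t\in T_2\setminus T_1$, so that $L_1$ has no leaf at $t$. The meet of the members of $T_1$ above $t$ belongs to $T_1$, so it lies strictly above $t$. The paths from $t$ to these members therefore all begin with the same edge. Hence $L_2$ has at most two leaves at $t$, and they determine no median.
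\end{proof}

\begin{lemma}\label{amalgam}
Orchards have the amalgamation property, including over the empty orchard.
\end{lemma}
\begin{proof}
Let $B^0$ be a common substructure of orchards $B^1$ and $B^2$. We first enlarge all three compatibly. Adjoin to each the same new root $\rho$, carrying two new leaves, and label any edge leaving $\rho$ by this pair of leaves.

Next, at each site of $B^0$ with fewer than two leaves, add new leaves until there are two. Insert the same leaves anywhere in the corresponding trees of $B^1$ and $B^2$. Give each node so created the pointer $\rho$ and any sign and numbering. A tree with two leaves has no nodes, so $B^0$ remains a substructure of both.

Now the tree of sites $T^0$ contains the root of $T^j$ and is closed under meets, for $j=1,2$. So $T^j$ is obtained from $T^0$ by subdividing edges and attaching subtrees. Form $T$ by subdividing each edge of $T^0$ first with its sites from $T^1$ and then with its sites from $T^2$, and attaching all the subtrees from both sides at their original sites. Then $T^1$ and $T^2$ embed in $T$, preserving meets.

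Edges in or leading into attached subtrees keep their labels. Along a subdivided edge of $T^0$, each site keeps the label of the edge by which it continued along that path. For the initial site this is unambiguous, since both labels agree with the label in $B^0$. Thus the functions $\lambda_i$ of $B^1$ and $B^2$ are preserved.

At a site outside $T^0$, keep the given trivalent tree. At a site $t\in T^0$, the tree $D_t^0$ has at least two leaves. So $D_t^j$ is obtained from it by subdividing edges and attaching one subtree at each subdivision point. Merge the two subdivisions of each edge in any order compatible with both, keeping all the attached subtrees.

Every node of the result comes from $D_t^1$ or $D_t^2$, and it comes from both only if it is a node of $D_t^0$. So it inherits a well-defined sign, numbering, and pointer. This gives an orchard containing $B^1$ and $B^2$ over $B^0$.
\end{proof}

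By Fra\"iss\'e's theorem, there is a countable homogeneous structure $M$ whose finitely generated substructures are, up to isomorphism, the orchards. From now on $G=\Aut(M)$.

\begin{proposition}\label{relational}
The set $M$ carries a finitely homogeneous structure with automorphism group $G$.
\end{proposition}
\begin{proof}
By Lemma~\ref{closure}, orchards with $n$ generators have bounded size. The language is finite, so $G$ is oligomorphic. Let $q$ bound the number of variables in the terms of that lemma. Give $M$ one relation for each of the finitely many $G$-orbits on $M^{4q}$.

Let $f:X\to X'$ be an isomorphism between finite substructures in this relational language. Then $f$ agrees with a member of $G$ on any $4q$ points of $X$. Extend $f$ to the generated orchards by evaluating the terms of Lemma~\ref{closure}. Equality, the relations of an orchard, and the graphs of its functions all have arity at most $4$. So the extension is well defined and is an isomorphism of orchards. It therefore extends to a member of $G$.

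This proves homogeneity. It also shows that each automorphism of the relational structure agrees with a member of $G$ on every finite set, and so belongs to $G$.
\end{proof}

\subsection{A loop}\label{secloop}

\begin{notation}
Let $T$ and $\Lambda=\bigsqcup_t\Lambda_t$ now denote the sites and leaves of $M$. A \emph{node} of $M$ at $t$ is a class of triples of distinct leaves in $\Lambda_t$, two triples being identified when they have the same median in an orchard containing both. A node has a sign and a pointer, and it partitions $\Lambda_t$ into three numbered branches. Let $N=N^+\sqcup N^-$ be the $G$-set of nodes, divided according to sign.

Put $Y=\bigsqcup_t\Lambda_t\times\Lambda_t\subseteq M^2$ and $F=k[Y]$. The two projections give a square of permutation modules
\[
\begin{array}{ccc}
    k[Y]&\longrightarrow&k[\Lambda]\\
    \downarrow&&\downarrow\\
    k[\Lambda]&\longrightarrow&k[T].
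\end{array}
\]
Its total kernel is
\[
    K=\bigoplus_{t\in T}I_t\otimes I_t\subseteq F,
\]
where $I_t\subseteq k[\Lambda_t]$ consists of the vectors whose coefficients sum to zero. This is the analog, site by site, of the top layer $G_2$ of the representable $\FI$-object $F_2$ in \cite[\S3.2]{Arro}.
\end{notation}

The map $\omega$ in the next proof is a form of the median cocycle of a tree; compare \cite{CFI}.

\begin{proposition}\label{loop}
There is a surjection of $G$-modules $K\to F\oplus F$.
\end{proposition}
\begin{proof}
For a node $u$ at $t$ and $x\in k[\Lambda_t]$, let $\beta_i^u(x)$ be the sum of the coefficients of $x$ over branch $i$ of $u$. For $x,y\in I_t$, put
\[
    \omega(x\otimes y)=\sum_{u\text{ at }t}\bigl(\beta_1^u(x)\beta_2^u(y)-\beta_2^u(x)\beta_1^u(y)\bigr)\,u.
\]
We check that the sum is finite. Let $S$ be the finite set of leaves occurring in $x$ or $y$. If $S$ misses branch $1$ or branch $2$ of $u$, the coefficient of $u$ vanishes. If $S$ misses branch $0$, then $\beta_2^u=-\beta_1^u$ on both $x$ and $y$, and it vanishes again. So only medians of triples from $S$ contribute, and we obtain a $G$-map $\omega:K\to k[N]$.

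Given a node $u$, choose a leaf $a_i$ in its branch $i$ for $i=0,1,2$. Then
\[
    \omega\bigl((a_1-a_0)\otimes(a_2-a_0)\bigr)=u.
\]
So $\omega$ is onto $k[N]=k[N^+]\oplus k[N^-]$.

Next, define a $G$-map $\theta:N\to Y$ by sending a node $u$ at a site $s$ to
\[
    \theta(u)=\bigl(\lambda_1(\pi(u),s),\lambda_2(\pi(u),s)\bigr).
\]
We claim that $\theta$ maps each of $N^+$ and $N^-$ onto $Y$. Let $(a,a')\in\Lambda_t\times\Lambda_t$. The set $\{t,a,a'\}$ is an orchard. Extend it by a child $s$ of $t$, with edge label $(a,a')$. Place at $s$ a tree with three leaves, whose node has pointer $t$ and the desired sign. By Fra\"iss\'e's theorem, this extension embeds in $M$ over $\{t,a,a'\}$, which proves the claim.

Composing $\omega$ with the two surjections $k[N^\pm]\to F$ finishes the proof.
\end{proof}

\begin{theorem}\label{counter}
There is a finitely homogeneous structure $M$ such that, for every field $k$, the module $k[M^2]$ contains a chain of submodules of order type $\Q$. In particular, $k[M^2]$ is neither noetherian nor artinian.
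\end{theorem}
\begin{proof}
Take the structure of Proposition~\ref{relational}. Since $0\ne F\subseteq k[M^2]$, it suffices to find the chain in $F$.

Call an inclusion $U\subseteq U'$ of submodules of $F$ \emph{wide} if $F$ is isomorphic to a subquotient of $U'/U$. Wide inclusions are strict, and $0\subseteq F$ is wide. If $U\subseteq U'$ is wide, then Proposition~\ref{loop} gives submodules
\[
    U\subseteq V\subseteq V'\subseteq U'\quad\text{with}\quad V'/V\cong F\oplus F.
\]
Let $U''$ be the preimage in $V'$ of $F\oplus0$. Then both $U\subseteq U''$ and $U''\subseteq U'$ are wide. Bisecting repeatedly, we obtain a strictly increasing chain indexed by the dyadic rationals in $(0,1)$.
\end{proof}

\begin{remark}
A pair of leaves determines no node, which is why the closure process of Lemma~\ref{closure} stops. A linear combination of pairs lying in the top layer can determine a node, which is why the recursion in Theorem~\ref{counter} continues forever.
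\end{remark}

\section{Further questions}

We have not determined the least arity in which finite length fails. Corollary~\ref{binary} shows that it is at least $3$, and we made no effort to economize in Proposition~\ref{relational}. Is there a ternary counterexample?

Finite rank is sufficient for finite length, but we do not claim that it is necessary. The simplest structures of infinite rank are the dense trees. For unrooted trees, the map $\omega$ shows that nodes can occur in a layer of the module of pairs, although no pair determines a node. A calculus for such structures would need derivatives that account for this.

Evans \cite{Evans} develops a duality for the permutation modules of Ramsey structures. We do not know whether finite length holds for all finitely homogeneous Ramsey structures.

Finally, our induction gives no explicit bound on the length of $k[M^n]$. For binary $M$, we would like a bound depending only on $n$ and on the number of orbits on $M^2$.

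\end{document}
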